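# Ivrii's conjecture holds for all semialgebraic plane domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all relations among reflections in real algebraic plane mirrors: they are generated by flat mirrors and by the commutation of confocal conics. It follows that periodic billiard trajectories have measure zero in every semialgebraic plane domain, and that no semialgebraic plane body is invisible along a set of rays of positive measure. These are the piecewise algebraic plane cases of conjectures of Ivrii and Plakhov. In higher dimension we prove Ivrii's conjecture for semialgebraic domains under one explicit condition at infinity.

## 1. Introduction

Josse and Pène [JP1] studied one reflection of a family of rays in an arbitrary algebraic mirror. We study arbitrarily many reflections. The central question about them is **Ivrii's conjecture**: in a Euclidean billiard, the periodic trajectories have measure zero in phase space. Ivrii [I] showed that it implies Weyl's conjecture on the second term of the eigenvalue asymptotics. Both conjectures are open in general [S].

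### Previous results

For all periods, Ivrii's conjecture is known for polygons, for strictly convex domains with analytic boundary [V1], for concave piecewise analytic domains [V2], and for $C^\infty$-generic domains [PS]. For arbitrary tables it is known for period 3 [R, Vo] and, in the plane, for period 4 [GK].

For algebraic tables the best previous results are the following, both in the plane.

* Glutsyuk [G1] proved it for **odd** periods, provided that no mirror passes through the circular points $(1:\pm i:0)$.
* Weinreich [W] proved it for all periods, for a curve whose coefficients are **algebraically independent** over $\mathbb Q$.

Glutsyuk also asked for a classification of the *$k$-reflective* complex billiards, those with a two-parameter family of $k$-periodic orbits. He solved the cases $k=3,4$ and conjectured that $k$ is always even [G1, G2, G3]. Plakhov's invisibility conjecture [P, Conjecture 8.2] was known in the plane for at most four reflections, and for an odd number of reflections under the hypothesis of [G1]; see [G1, G3].

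### New results

The boundary of a semialgebraic domain consists of finitely many smooth pieces of algebraic hypersurfaces and a set of codimension at least two. We include in the latter the singular points of the hypersurfaces. Trajectories that meet this set or graze the boundary form a null set and are discarded, as usual.

**Theorem A.**

1. *In every semialgebraic domain of $\mathbb R^2$, the periodic billiard trajectories have measure zero.*
2. *For every semialgebraic body in $\mathbb R^2$, the oriented lines that hit it and leave along the same oriented line after finitely many reflections have measure zero.*

There is no assumption of convexity, smoothness or genericity, and no restriction on the period.

**Theorem B.** *Let $n\ge3$ and let $\Omega\subset\mathbb R^n$ be a semialgebraic domain. Suppose that $\partial\Omega\subset\{f=0\}$ for a real polynomial $f$ whose top-degree form is not divisible by $x_1^2+\dots+x_n^2$. Then the periodic billiard trajectories in $\Omega$ have measure zero.*

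By [I], every bounded domain with $C^\infty$ boundary covered by Theorem A or B satisfies **Weyl's conjecture**. That is, the number of Dirichlet $(-)$ or Neumann $(+)$ eigenvalues below $\mu^2$ is
$$\frac{\omega_n|\Omega|}{(2\pi)^n}\,\mu^n\mp\frac{\omega_{n-1}|\partial\Omega|}{4(2\pi)^{n-1}}\,\mu^{n-1}+o(\mu^{n-1}),$$
where $\omega_n$ is the volume of the unit ball.

Theorem A follows from **Theorem C** in §2, which classifies the $k$-reflective complex billiards with real algebraic mirrors for every $k$. **Corollary D** in §6 extends the birationality theorem for caustics [JP2, C] to any number of reflections in a real mirror.

### Method

Each reflection requires choosing an intersection point of a line with a mirror. We show that successive choices are Galois-independent, so a two-parameter family of trajectories cannot close up. A dependence would force a product of two discriminants to be a square. A descent argument reduces this to a statement about a single mirror. The one deep external input is the algebraic theorem behind the polynomial Birkhoff conjecture [BM, G4], quoted in §3.

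## 2. Chains of reflections

A *mirror* is an irreducible algebraic curve $C\subset\mathbb C^2$ with infinitely many real points. It is *flat* if it is a line and *curved* otherwise.

We identify the line $ax+by+c=0$ with the covector $\xi=(a,b,c)$, a point of the dual plane $\mathbb P^*$. Put $q(\xi)=a^2+b^2$. We use the same letter for a quadratic form and its bilinear form. A line is *isotropic* if $q(\xi)=0$. Reflection in a non-isotropic line $\eta$ acts on covectors by
$$R_\eta\xi=\xi-2\,\frac{q(\xi,\eta)}{q(\eta)}\,\eta .$$

Fix an algebraically closed field $\mathbb F$ of transcendence degree 2 over $\mathbb C$. A line $\ell$ over $\mathbb F$ is *generic* if its field of definition $\mathbb C(\ell)$ has transcendence degree 2. It then meets a mirror $C$ of degree $d$ transversally in $d$ points. Each such point $A$ is a generic point of $C$, so the reflection $R_A$ in the tangent at $A$ is defined. We have $\mathbb C(\ell,A)=\mathbb C(R_A\ell,A)$, and $R_A\ell$ is again generic. Also $R_A\ell\neq\ell$, because tangents and normals to $C$ are not generic.

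A *chain* is a sequence $\ell_0,A_1,\ell_1,\dots,A_k,\ell_k$ in which $\ell_0$ is generic, the *vertex* $A_j$ lies on $\ell_{j-1}$ and on some mirror, and $\ell_j=R_{A_j}\ell_{j-1}$. Its *holonomy* is the isometry $R_{A_k}\cdots R_{A_1}$. It is *closed* if $\ell_k=\ell_0$. The generic orbit of a $k$-reflective billiard is a closed chain.

### Discriminants

Let $C$ be a curved mirror of degree $d$, with dual curve $C^\vee\subset\mathbb P^*$. We use two standard facts about line sections in characteristic zero [ACGH, Ch. III, §1].

* The Galois group of $C\cap\ell$ over $\mathbb C(\ell)$ is $S_d$. Its sign character corresponds to $\sqrt{\Delta_C(\ell)}$, where the *discriminant* $\Delta_C$ is a rational function on $\mathbb P^*$, defined modulo squares.
* $\Delta_C$ has odd order along $C^\vee$, since a general tangent is simple. It has even order along the dual of any other curved mirror, whose general tangent is transversal to $C$.

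If $C$ is a conic with $C^\vee=\{Q=0\}$, we can take $\Delta_C=Q/a^2$. Two conics are *confocal* if, after scaling, their forms satisfy $Q'=Q+\lambda q$. Every conic is confocal with itself. The following lemma is classical; we include a proof because we need the holonomy.

**Lemma 1.** *Let $C,C'$ be confocal conics.*

(a) *If $A\in C$ lies on the line $\xi$, then $Q'(R_A\xi)=Q'(\xi)$.*

(b) *If $C\ne C'$, a chain reflecting in $C$ and then in $C'$ can be replaced by one reflecting in $C'$ and then in $C$, with the same ends and the same holonomy.*

*Proof.* (a) The tangent $\eta$ at $A$ satisfies $Q(\eta)=Q(\eta,\xi)=0$. So $R_\eta$ preserves both $Q(\xi)$ and $q(\xi)$.

(b) Scale so that $Q'=Q+q$. Let $\xi$ be the middle line. Let $\eta,\zeta$ be the tangents to $C,C'$ at the two vertices, with $q(\eta)=q(\zeta)=1$. Put
$$\alpha=Q(\eta,\zeta),\quad \beta=Q'(\eta,\zeta),\quad \eta'=\eta+2\alpha\zeta,\quad \zeta'=\zeta-2\beta\eta .$$
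Substitution gives
$$Q'(\zeta')=Q'(\zeta',R_\eta\xi)=0,\qquad Q(\eta')=Q(\eta',R_\zeta\xi)=0 .$$
So $\zeta'$ touches $C'$ at a point of the first line $R_\eta\xi$, and $\eta'$ touches $C$ at a point of the last line $R_\zeta\xi$.

In the Clifford algebra of $q$ we have $R_\eta x=-\eta x\eta^{-1}$ and $\eta\zeta+\zeta\eta=2(\beta-\alpha)$. Hence $\zeta'\eta=\zeta\eta-2\beta=-\eta'\zeta$. Thus $R_{\zeta'}R_\eta=R_{\eta'}R_\zeta$, that is, $R_{\eta'}R_{\zeta'}=R_\zeta R_\eta$. ∎

The following *moves* therefore preserve the ends and the holonomy of a chain.

* **(M1)** Cancel two consecutive reflections at the same vertex.
* **(M2)** Replace a reflection in a flat mirror $\eta$ followed by a reflection at $A\in C$ with the reflection at $R_\eta A\in R_\eta C$ followed by the reflection in $\eta$.
* **(M3)** Interchange consecutive reflections in distinct confocal conics, as in Lemma 1(b).

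**Theorem C.** *These moves transform every closed chain into a chain, possibly empty, with only flat mirrors. The holonomy of every closed chain is the identity. In particular its number of reflections is even.*

For fields $F\subset L$, we say that $g\in L^\times$ *descends to $F$ in $L$* if $fg$ is a square in $L$ for some $f\in F^\times$. The next two sections show that discriminants do not descend through reflections in a single mirror, apart from the confocal case.

## 3. Mirrors of degree at least three

We quote the following result [G4, Theorem 1.25], which builds on work of Bialy and Mironov [BM].

**Theorem (Bialy–Mironov, Glutsyuk).** *Let $\gamma\subset\mathbb P^*$ be an irreducible complex curve other than a line. Let $G$ be a nonconstant rational function on $\mathbb P^*$ with poles in $\{q=0\}$. Suppose that for each $\eta\in\gamma$ with $q(\eta)\ne0$, the restriction of $G$ to the tangent line to $\gamma$ at $\eta$ is $R_\eta$-invariant. Then $\gamma$ is a conic.*

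By continuity it suffices to check the hypothesis at the generic point of $\gamma$.

Fix a mirror $C$ of degree $d\geq3$ and an algebraically closed field $\Bbbk$ of transcendence degree 1 over $\mathbb C$. A nonconstant line over $\Bbbk$ is a generic point of a unique irreducible curve in $\mathbb P^*$. Call its reflection at a point $A\in C$ *regular* if $A$ is nonconstant and the line is transversal to $C$ at $A$. The reflected line is nonconstant, since it contains $A$.

Define a graph whose nodes are the irreducible curves of $\mathbb P^*$ not contained in $\{q=0\}$. Join $\Gamma$ to $\Gamma'$ if a regular reflection takes a generic point of $\Gamma$ to one of $\Gamma'$. This relation is symmetric. All generic points of $\Gamma$ are conjugate under $\operatorname{Aut}(\Bbbk/\mathbb C)$. Hence each node has at most $d$ neighbours, and every path lifts to a sequence of regular reflections.

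**Lemma 2.** *Every connected component of this graph is infinite.*

*Proof.* We pass from an invariant curve to an integral, as Glutsyuk does for complex caustics [G5]. Suppose a component is finite, and let $\Phi$ be the product of the equations of its nodes.

Take a nonconstant $A\in C(\Bbbk)$, with tangent $\eta$. The pencil $\Lambda$ of lines through $A$ is the tangent line to $C^\vee$ at $\eta$. All its members are nonconstant, so each zero of $\Phi|_\Lambda$ is a generic point of exactly one node. By biduality these zeros are simple, except possibly $\eta$.

The linear involution $R_\eta$ fixes the point $\eta$ and, by the definition of the graph, permutes the other zeros. So $\Phi\circ R_\eta=\pm\Phi$ on $\Lambda$. The quoted theorem, applied to $G=\Phi^2/q^{\deg\Phi}$, shows that $C^\vee$ is a conic. Then $C$ is a conic, a contradiction. ∎

**Lemma 3.** *Consider a chain of $r\ge1$ reflections in $C$, with consecutive vertices distinct. Suppose its field of definition $E$ has degree $d(d-1)^{r-1}$ over $\mathbb C(\ell_0)$. Let $g$ be a rational function on $\mathbb P^*$ of odd order along the dual of some curved mirror. Then $g(\ell_r)$ does not descend to $\mathbb C(\ell_0)$ in $E$.*

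*Proof.* Let $V$ be the complex variety of sequences of $r$ transversal reflections at smooth points of $C$ with non-isotropic tangents, consecutive vertices being distinct. Both maps $\ell_0,\ell_r:V\to\mathbb P^*$ are étale, with $d(d-1)^{r-1}$ points in the generic fibre. By the degree assumption, $V$ is irreducible with function field $E$.

Suppose $f(\ell_0)g(\ell_r)$ is a square in $E$. A path $\Gamma_0,\dots,\Gamma_r$ through distinct nodes lifts to a point of $V(\Bbbk)$, which is the generic point of a curve in $V$. Taking orders along that curve gives
$$\operatorname{ord}_{\Gamma_0}f\equiv\operatorname{ord}_{\Gamma_r}g\pmod 2 .$$
The reversed path gives the same congruence with $f$ and $g$ interchanged.

Let $\Sigma$ be the set of nodes along which $f$ or $g$ has odd order. It is finite and nonempty. We have shown that every such path starting in $\Sigma$ ends in $\Sigma$. But by Lemma 2 and local finiteness, some node is at distance exactly $r$ from $\Sigma$. A shortest path to it gives a contradiction. ∎

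## 4. Conics

Let $C$ be a conic mirror, and identify its projective closure with $\mathbb P^1$. The chord map $\pi:\mathbb P^1\times\mathbb P^1\to\mathbb P^*$ is a double cover branched along $C^\vee$. Put
$$H(t;z,z')=(Q-tq)(\pi(z,z')),$$
a symmetric form of bidegree $(2,2)$ in $(z,z')$.

Let $\mathcal E$ be the curve $H(t;z_0,z_1)=0$ over the field $\mathbb C(t)$. Its function field is $\mathbb C(z_0,z_1)$, with $t=Q/q$. The conic $Q-tq=0$ over $\mathbb C(t)$ is smooth, so it contains no line. Hence both projections of $\mathcal E$ to $\mathbb P^1$ are finite double covers. Define automorphisms of $\mathcal E$ by
$$\sigma(z_0,z_1)=(z_1,z_0),\qquad T(z_0,z_1)=(z_1,z_2),$$
where $z_0,z_2$ are the two roots of $H(t;z_1,\cdot)$. Then $\sigma T\sigma=T^{-1}$, and $T$ is the billiard map by Lemma 1(a). Put $z_j=z_0\circ T^j$ for $j\in\mathbb Z$.

The residue field of a closed point $p\in\mathcal E$ is the function field of a smooth projective complex curve $Z_p$, on which $t$ is nonconstant. There are two possibilities.

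* If $z_0,z_1$ are both constant on $Z_p$, then $Q=q=0$ at $p$. So $z_0=z_1$ and $\sigma p=p$.
* Otherwise $p$ is a smooth point of $\mathcal E$, and is the generic point of a curve in $\mathbb P^1\times\mathbb P^1$.

Write $\varphi(j)$ for the degree of the map $z_j:Z_p\to\mathbb P^1$.

**Lemma 4.** *Suppose that $z_0$ is nonconstant on $Z_p$.*

(a) *The function $\varphi$ is unbounded. In particular the $T$-orbit of $p$ is infinite.*

(b) *There is no $s\ge2$ with $\varphi(0)=\varphi(1)=\varphi(s)=\varphi(s+1)=1$.*

*Proof. Noncircular ellipses and hyperbolas.* On the pencil of lines through a point $z$ of the conic, $Q$ is a nonzero form with a double zero at the tangent. If $z$ is an affine point, $q$ has two distinct zeros on this pencil. If $z$ is at infinity, $q$ is nonzero with a double zero at the line at infinity, which is not the tangent.

So $H(t;z,\cdot)$ is nonzero for all $(z,t)\in\mathbb P^1\times\mathbb P^1$. It defines a morphism of bidegree $(2,1)$ to $\operatorname{Sym}^2\mathbb P^1=\mathbb P^2$, sending $(z_j,t)$ to $\{z_{j-1},z_{j+1}\}$. Therefore
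$$\varphi(j-1)+\varphi(j+1)=2\varphi(j)+\deg t .$$
Thus $\varphi$ is strictly convex, which gives (a) and (b).

*Circles.* Use $z=x+iy$ on the unit circle. Then $z_j=z_0\rho^j$, and $t$ is a constant multiple of $\rho+\rho^{-1}-2$, so $\rho$ is nonconstant. At a zero of $\rho$ we have $\operatorname{ord}z_j=a+jb$ with $b\ge1$. Since $\varphi(j)\ge|a+jb|$, we get (a). If $\varphi(0)=\varphi(s+1)=1$, then $(s+1)b\le2$, which gives (b).

*Parabolas.* Use $z=x$ on $y=x^2$, so that $H=(z-z')^2-t(1+(z+z')^2)$. With the nonconstant function $\lambda=2(1+t)/(1-t)$, we get
$$z_{j-1}+z_{j+1}=\lambda z_j,\qquad z_j^2+z_{j+1}^2-\lambda z_jz_{j+1}=\frac{\lambda-2}4. \tag{1}$$
At a pole of $\lambda$, put $o_j=-\operatorname{ord}z_j$. The first equation gives $\max(o_{j-1},o_{j+1})\ge o_j+1$ whenever $z_j\neq0$. So $o_j$ increases without bound in one direction from $j=0$, which proves (a). It also follows that
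$$\max_{1\le j\le s}o_j\le\max(o_0,o_{s+1})-1. \tag{2}$$

Suppose (b) fails. By (2), $z_1$ is regular at every pole of $\lambda$. Hence $\lambda$ is regular at the pole $P$ of $z_1$. The second equation in (1) is monic in both $z_j$ and $z_{j+1}$, so every $z_j$ has a pole at $P$. Having degree one, $z_0$ and $z_{s+1}$ have no other pole.

By (2) again, $z_1$ and $z_2$ vanish at each pole of $\lambda$. Divide the second equation in (1), with $j=1$, by $\lambda$ and evaluate at such a pole. This gives $0=1/4$, a contradiction. ∎

**Lemma 5.** *Let $g$ be a rational function on $\mathbb P^*$ of odd order along the dual of a curved mirror $C'$ that is not a conic confocal with $C$. Let $\ell=\pi(z_0,z_1)$, and let $\ell_{\pm r}=\pi T^{\pm r}(z_0,z_1)$ with $r\ge1$. Then*
$$x=g(\ell_r)\,g(\ell_{-r})\in\mathbb C(\ell)$$
*is not a square times a product, possibly empty, of discriminants of conics.*

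*Proof.* Let $D$ be the finite set of smooth closed points of $\mathcal E$ at which $g\circ\pi$ has odd order. Then $\sigma D=D$. The corresponding set for $x$ is the symmetric difference $D'$ of $T^rD$ and $T^{-r}D$. Since $\sigma$ interchanges these two sets, it fixes no point of $D'$.

The function $Q/q$ is nonconstant on $C'^\vee$, and $C'^\vee$ is not the branch curve of $\pi$. So a component of $\pi^{-1}(C'^\vee)$ gives a point $p\in D$. On it $z_0$ is nonconstant, because $C'^\vee$ is not a line. By Lemma 4(a), the orbit of $p$ is infinite.

Let $T^ap$ and $T^bp$ be the first and last points of $D$ on this orbit. Then $T^{a-r}p$ and $T^{b+r}p$ belong to $D'$, and they differ by $T^s$ with $s\ge2$. They are not fixed by $\sigma$, so they are generic points of curves in $\mathbb P^1\times\mathbb P^1$.

Suppose the lemma is false. Then each of these two curves $Z$ lies over the dual of a conic. The preimage of that dual has bidegree $(2,2)$, contains no fibre of either projection, and splits as $Z\cup\sigma Z$. So $Z$ has bidegree $(1,1)$. This contradicts Lemma 4(b) at the point $T^{a-r}p$. ∎

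## 5. Successive reflections are independent

### Two facts about fields

All fields here have characteristic zero.

**Lemma 6.** *Let $L/F$ have degree $e\ge2$, discriminant $\Delta$, and Galois closure with group $S_e$. If a nonsquare $y\in F$ becomes a square in $L$, then $e=2$ and $y\Delta$ is a square in $F$.*

*Proof.* There is no proper intermediate field, so $L=F(\sqrt y)$. ∎

**Lemma 7.** *Let $N/K$ be finite Galois, and let $E/K$ be finite and linearly disjoint from $N$. Suppose that no nonsquare of $N$ becomes a square in $NE$. If $g\in E^\times$ descends to $N$ in $NE$, then it descends to $K$ in $E$.*

*Proof.* Let $yg$ be a square in $NE$, with $y\in N^\times$. Every $\tau\in\operatorname{Gal}(N/K)$ extends to an automorphism of $NE$ fixing $E$. So $y\,\tau(y)$ is a square in $NE$, and hence in $N$. Thus $N'=N(\sqrt y)$ is Galois over $K$.

By hypothesis $[N'E:NE]=[N':N]$. So restriction identifies $\operatorname{Gal}(N'E/E)$ with $\operatorname{Gal}(N'/K)$. Since $\sqrt g\in N'E$, we get $E(\sqrt g)=EK'$ for some $K'/K$ of degree at most two. This is the assertion. ∎

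### Reduced words

A *step* is either one reflection in a mirror of degree at least three, or a nonempty sequence of consecutive reflections in one conic. A *word* of length $m$ is a chain divided into $m$ steps. In this section $\ell_0,\dots,\ell_m$ denote only the ends of the steps. Step $j$ goes from $\ell_{j-1}$ to $\ell_j$ and has mirror $C_j$, with discriminant $\Delta_j$.

A word is *reduced* if both of the following hold.

* Consecutive vertices of the chain are distinct.
* Whenever $C_i=C_j$ is a conic and $i<j$, some $C_h$ with $i<h<j$ is not a conic confocal with it.

Subwords and reversals of reduced words are reduced.

Let $K_{i,j}$ be the field of definition of the subword from $\ell_i$ to $\ell_j$, and put $K_i=K_{i,i}=\mathbb C(\ell_i)$. The field $K_{j-1,j}$ is generated over $K_{j-1}$ by the first vertex of step $j$, and over $K_j$ by its last vertex.

Let $P_j$ be the set of choices for that first vertex. It is $C_j\cap\ell_{j-1}$, with the preceding vertex removed if $j>1$ and $C_{j-1}=C_j$. In a reduced word, $|P_j|\ge2$.

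Lemma 1(a) has the following consequence. If $C_{i+1},\dots,C_j$ and $C'$ are confocal conics, then
$$K_{i,j}=K_i\Big(\sqrt{\Delta_h(\ell_i)}:i<h\le j\Big),\qquad \frac{\Delta_{C'}(\ell_j)}{\Delta_{C'}(\ell_i)}\ \text{is a square in }K_{i,j}. \tag{3}$$

**Proposition 8.** *Every reduced word of length $m\ge1$ has the following properties.*

**(L)** *If $m\ge3$, or if $m=2$ and $C_1\ne C_2$, then $M(C_1\cap\ell_1)$ and $M(C_m\cap\ell_{m-1})$ are linearly disjoint over $M=K_{1,m-1}$.*

**(F)** *The Galois group of $P_m$ over $K_{0,m-1}$ is the full symmetric group of $P_m$.*

**(N)** *Let $g$ be a rational function on $\mathbb P^*$ of odd order along the dual of a curved mirror $C'$. Suppose that $C'$ and $C_m$ are not confocal conics. Then $g(\ell_m)$ does not descend to $K_0$ in $K_{0,m}$.*

*Proof.* We use induction on $m$. Assume the proposition for shorter words. We first deduce the following for reduced words of length $k$, where $2\le k\le m$.

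**(N′)** *If $\Delta_k(\ell_{k-1})$ descends to $K_0$ in $K_{0,k-1}$, then $C_1,\dots,C_k$ are confocal conics.*

Suppose they are not. Let $r<k$ be the largest index such that $C_r$ and $C_k$ are not confocal conics. The mirrors $C_h$ with $r<h<k$, if there are any, are conics confocal with $C_k$ and different from it. By (3) and Kummer theory, there is a function
$$g=\Delta_k\prod_{h\in J}\Delta_h,\qquad J\subset\{r+1,\dots,k-1\},$$
such that $g(\ell_r)$ descends to $K_0$ in $K_{0,r}$. This $g$ has odd order along $C_k^\vee$, contradicting (N) in length $r$.

We now prove (L), (F) and (N) for all words of length $m$, in this order.

**Proof of (L).** By (F) for shorter words, both extensions are Galois with full symmetric groups. Suppose that their intersection is larger than $M$.

Every proper normal subgroup of a symmetric group lies in the alternating group. So the intersection contains the unique quadratic subextension of each field, and these two subextensions coincide. Hence
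$$\Delta_1(\ell_1)\,\Delta_m(\ell_{m-1})\ \text{is a square in }K_{1,m-1}. \tag{4}$$
If $m=2$, this is impossible, because $\Delta_1\Delta_2$ has odd order along $C_1^\vee$.

If $m\ge3$, apply (N′) to the word from $\ell_1$ to $\ell_m$ and to the reversed word from $\ell_{m-1}$ to $\ell_0$. It shows that all the $C_j$ are confocal conics. They are distinct because the word is reduced. By (3), (4) and Kummer theory, a product of distinct $\Delta_j$ that includes $\Delta_1$ is a square on $\mathbb P^*$. Its order along $C_1^\vee$ is odd, a contradiction.

**Proof of (F).** For $m=1$ the group is $S_d$, where $d=\deg C_1$. For $m=2$ and $C_1=C_2$ it is the point stabilizer $S_{d-1}$. In the remaining cases the group over $M$ is full by induction. By (L) it stays full over $K_{0,m-1}\subset M(C_1\cap\ell_1)$.

**Proof of (N) when $C=C_m$ has degree $d\ge3$.** Let $p\geq 0$ be minimal with $C_{p+1}=\dots=C_m=C$. Put
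$$g_j=\Delta_C(\ell_j)\quad(p<j<m),\qquad g_m=g(\ell_m).$$
We prove the following for $i=p,p-1,\dots,0$:
$$\text{for every } p<j\le m,\ \ g_j\text{ does not descend to }K_{i,p}\text{ in }K_{i,j}. \tag{$*_i$}$$
Statement $(*_0)$ implies (N). Statement $(*_p)$ is Lemma 3, whose degree hypothesis follows from (F).

Assume $(*_i)$ with $i\ge1$. Put $K=K_{i,p}$ and $N=K(C_i\cap\ell_i)$. The field $N$ is Galois over $K$ and contains $K_{i-1,p}$.

For $p<j\leq m$, apply (F) to the word from $\ell_i$ to $\ell_j$, and (L) to the word from $\ell_{i-1}$ to $\ell_j$. The case excluded from (L) does not occur, since $C_p\ne C$. We find that $P_j$ has full symmetric Galois group over both $K_{i,j-1}$ and $NK_{i,j-1}$. Comparing degrees, $N$ and $K_{i,j}$ are linearly disjoint over $K$.

We show by induction on $j$ that $g_j$ does not descend to $N$ in $NK_{i,j}$. Suppose that a nonsquare $y\in N$ becomes a square in the tower
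$$N=NK_{i,p}\subset NK_{i,p+1}\subset\dots\subset NK_{i,j},$$
and let this first happen in $NK_{i,h}$. By Lemma 6, $|P_h|=2$. Since $|P_{p+1}|=d\geq3$, we have $h>p+1$. By Lemma 6 again, $y\,g_{h-1}$ is a square in $NK_{i,h-1}$. This contradicts the induction hypothesis on $j$.

So no nonsquare of $N$ becomes a square in $NK_{i,j}$. Lemma 7 and $(*_i)$ now show that $g_j$ does not descend to $N$ in $NK_{i,j}$. Since $K_{i-1,p}\subset N$ and $K_{i-1,j}\subset NK_{i,j}$, we obtain $(*_{i-1})$.

**Proof of (N) when $C_m$ is a conic.** Suppose that $y\,g(\ell_m)$ is a square in $K_{0,m}$, with $y\in K_0^\times$. Let $x\in K_{m-1}$ be the norm of $g(\ell_m)$ from $K_{m-1,m}$. This is the function $x$ of Lemma 5.

By (F), the extension $K_{0,m}/K_{0,m-1}$ is quadratic. Taking norms shows that $x$ is a square in $K_{0,m-1}$. By Lemma 5, it is not a square in $K_{m-1}$.

Consider the tower $K_{m-1}\subset K_{m-2,m-1}\subset\dots\subset K_{0,m-1}$, and let $x$ first become a square in $K_{i-1,m-1}$. By (F) for reversed words and Lemma 6, the extension $K_{i-1,m-1}/K_{i,m-1}$ is quadratic and $x\,\Delta_i(\ell_i)$ is a square in $K_{i,m-1}$.

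If $i=m-1$, it follows that $C_i$ is a conic. If $i<m-1$, then (N′) for the reversed word from $\ell_{m-1}$ to $\ell_{i-1}$ shows that $C_i,\dots,C_{m-1}$ are confocal conics. In both cases, (3) and Kummer theory express $x$ as a square in $K_{m-1}$ times a product of discriminants of conics. This contradicts Lemma 5. ∎

**Corollary 9.** *In a nonempty reduced word, the last line $\ell_m$ is not defined over $\mathbb C(\ell_0)$.*

*Proof.* Suppose it is. By (F), some automorphism of $\mathbb F$ over $K_{0,m-1}$ moves the first vertex of the last step. It fixes both $\ell_{m-1}$ and $\ell_m$.

If $\deg C_m\ge3$, these two distinct lines then have two common points, which is absurd.

If the last step consists of $r$ reflections in a conic, then $K_{m-1,m}$ is quadratic over both $K_{m-1}$ and $K_m$, and the two covering involutions coincide. In the notation of §4 this says $\sigma=T^{-r}\sigma T^r$. So $T^{2r}=1$, contradicting Lemma 4(a). ∎

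## 6. The plane theorems

**Proof of Theorem C.** Use (M2) to move all flat reflections to the end. Their product is a constant isometry. So the remaining initial part of the chain ends at a line defined over $\mathbb C(\ell_0)$.

Apply (M1) and (M3) to this initial part, minimizing first the number of reflections and then the number of steps. Consecutive vertices are now distinct. If two steps in the same conic were separated only by confocal conics, (M3) would merge a closest such pair. So the result is a reduced word, and by Corollary 9 it is empty.

The holonomy is therefore a constant isometry fixing a generic line. It fixes every line, so it is the identity. ∎

**Proof of Theorem A.** There are countably many finite sequences of boundary mirrors, so fix one, $C_1,\dots,C_k$. Let $W$ be the set of tuples $(\ell_0,A_1,\dots,A_k)$ arising from real periodic, respectively invisible, trajectories with this sequence. It suffices to show that the lines $\ell_0$ occurring in $W$ form a null set.

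Suppose not. Then they are Zariski dense, so some irreducible component $U$ of the complex Zariski closure of $W$ dominates $\mathbb P^*$. The generic point of $U$ is a closed chain. By Theorem C, the holonomy $h=R_{A_k}\cdots R_{A_1}$ is the identity at every point of the nonempty set $W\cap U$.

Take such a real trajectory. Let $v_0,\dots,v_k=v_0$ be its unit velocities, and put $l_j=|A_{j+1}-A_j|$ for $1\le j<k$. Since $R_{A_j}(A_j-sv_{j-1})=A_j-sv_j$ for all $s$, induction gives
$$h(A_1)=A_k-(l_1+\dots+l_{k-1})\,v_0 .$$
Now $h(A_1)=A_1$ yields
$$\sum_{j=1}^{k-1}l_jv_j=A_k-A_1=\Big(\sum_{j=1}^{k-1}l_j\Big)v_0 .$$
Since all $l_j>0$, this forces $v_1=v_0$. (If $k=1$, that equality is already given.) But a transversal reflection changes the velocity. This contradiction proves both parts. ∎

The *$r$-th caustic* of a source $S$ is the envelope of the complex rays from $S$ after $r$ reflections, consecutive vertices being distinct.

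**Corollary D.** *Let $C$ be a curved mirror and $r\ge1$. For a general source $S$, the curve of trajectories from $S$ with $r$ reflections in $C$ is irreducible, and it maps birationally onto the $r$-th caustic.*

*Proof.* The variety $V$ in the proof of Lemma 3 is irreducible by (F). For a conic, the analogous variety is birational to $C\times C$. By Bertini's theorem, the preimage $V_S\subset V$ of a general pencil is irreducible.

Two distinct generic members of $V$ with the same last line have different first lines. Otherwise one, followed by the reverse of the other, would cancel down to a nonempty closed reduced word, contradicting Corollary 9. A general point of one first line therefore lies on none of the others. So $\ell_r$ is birational from $V_S$ onto its image.

Let $H_0,H_r$ be the pullbacks of the line class by $\ell_0,\ell_r$ to a smooth projective model of $V$ on which both maps are regular. The image of $V_S$ has degree $H_0\cdot H_r$. The Hodge index theorem gives $H_0\cdot H_r\ge H_0^2=H_r^2=d(d-1)^{r-1}\ge2$. So the image is not a line, and by biduality it is birational to its envelope. ∎

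## 7. Higher dimension: proof of Theorem B

We degenerate a periodic family to trajectories with isotropic edges, as Glutsyuk [G1] did in the plane, and observe that the perimeter tends to zero. The use of valuations is in the spirit of the proof of the bellows conjecture in [CSW].

In this section $q(x)=x_1^2+\dots+x_n^2$. Suppose the periodic trajectories have positive measure. Then so do those that hit a fixed cyclic sequence of irreducible hypersurfaces $X_j=\{f_j=0\}$, $j\in\mathbb Z/k$. Each $f_j$ is a real factor of $f$, so its top-degree form is not divisible by $q$. These trajectories satisfy
$$A_j\in X_j,\qquad q(v_j)=1,\qquad A_{j+1}=A_j+l_jv_j,\qquad v_j=v_{j-1}-2\,\frac{v_{j-1}\cdot N_j}{q(N_j)}\,N_j,$$
where $N_j=\nabla f_j(A_j)$ and $l_j>0$.

The pairs $(A_1,v_1)$ are Zariski dense in $X_1\times\{q=1\}$. Choose an irreducible component $U$ of the complex Zariski closure of the set of tuples $(A_j,v_j,l_j)_j$ that dominates this variety. On $U$, the perimeter $L=\sum l_j$ satisfies
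$$dL=\sum_j v_j\cdot(dA_{j+1}-dA_j)=\sum_j(v_{j-1}-v_j)\cdot dA_j=0 .$$
So $L$ is constant on $U$. It is positive, because $U$ contains a real trajectory.

Let $Y=\{q=0\}\subset\mathbb P^{n-1}$, which is irreducible since $n\ge3$. It is the divisor at infinity of $\{q=1\}$. Extend the valuation of the divisor $X_1\times Y$ to a valuation $\nu$ of $\mathbb C(U)$, and denote residues by a bar. Let $t$ be the inverse of the first coordinate of $v_1$, so that $\nu(t)>0$. Put $e_j=tv_j$.

**Claim.** *For every $j$, the vectors $A_j$ and $e_j$ are $\nu$-integral, $\bar e_j\ne0$, and $(\bar A_j,[\bar e_j])$ is a generic point of $X_j\times Y$. Moreover $l_j/t$ is $\nu$-integral.*

The first sentence holds for $j=1$ by construction. Assume it for $j$. None of the top-degree forms of the $f_i$ vanishes at $\bar e_j$. The element $s=l_j/t$ is a root of the polynomial $f_{j+1}(A_j+se_j)$, whose coefficients are integral and whose leading coefficient is a unit. So $s$ and $A_{j+1}$ are integral.

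The line through $\bar A_j$ with direction $\bar e_j$ meets $X_j$ in finitely many points. Its field of definition therefore has transcendence degree $\dim(X_j\times Y)=2n-3$. This line is also determined by $(\bar A_{j+1},[\bar e_j])$. Hence that pair is a generic point of $X_{j+1}\times Y$.

The function $q(\nabla f_{j+1})$ is positive at the real smooth points of $X_{j+1}$, so it is nonzero at the generic point $\bar A_{j+1}$. Thus the reflection at $A_{j+1}$ is an involution with integral coefficients. So $e_{j+1}$ is integral with nonzero residue. The pair $(\bar A_{j+1},[\bar e_{j+1}])$ generates the same field as $(\bar A_{j+1},[\bar e_j])$, so it is generic too. This proves the claim.

By the claim, $\nu(l_j)\ge\nu(t)>0$ for all $j$, and so $\nu(L)>0$. This is impossible for a nonzero constant. ∎
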